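\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathrm P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Failure of the zero--one law and of the law of large numbers\\ for random walks in rapidly mixing random environments}
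\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in every dimension $d\ge3$, stationary uniformly elliptic environments in which any set of height $r$ is exactly independent of everything at distance more than $Kr(\log r)^K$ from it, and in which a ballistic random walk has a random limiting velocity, or no asymptotic direction at all. The directional zero--one law, which Bramson, Zeitouni and Zerner disproved under polynomial mixing, is therefore not restored by any faster rate in their definition. A second construction shows that the limit theorems known in the plane under polynomial decoupling of boxes are false in higher dimensions, for every exponent. The main tool is a hierarchy of networks, each of which hides the next one and has its errors corrected by it.
\end{abstract}

\section{Introduction}

A basic question about a random walk in a random environment (RWRE) is whether its large-scale motion is deterministic. One asks for a law of large numbers (LLN), for an asymptotic direction, or at least for the zero--one law, which says that transience in a given direction has probability $0$ or $1$. For i.i.d.\ environments the question goes back to \cite{Kalikow}. A LLN was obtained under a ballisticity condition in \cite{SZ}, and the planar zero--one law in \cite{ZM}. Recent preprints establish the zero--one law in dimension $d\ge3$ for elliptic i.i.d.\ environments \cite{OA1} and for uniformly elliptic environments with a finite range of dependence \cite{OA2}.

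Much work has been done to replace independence by decay of correlations. In \cite{CZ,RA,Guo}, this decay is uniform and applies to unbounded regions such as cones. In \cite{BHT}, a LLN was proved for one-dimensional dynamic environments assuming only that events in two distant boxes have polynomially small covariance. This was extended to finite-range jumps in \cite{Allasia_a}. Under an assumption of the same kind, Allasia \cite{Allasia} showed that ballistic walks in static environments on $\ZZ^2$ have a deterministic asymptotic direction. These proofs rely on planarity. The theorem of \cite{ABBT} holds in all dimensions, but it requires a random Markov property in addition to decoupling.

In the other direction, the zero--one law fails for some ergodic environments \cite{ZM}. Bramson, Zeitouni and Zerner \cite{BZZ} found a counterexample in dimension $d\ge3$ which is uniformly elliptic and polynomially mixing, and Heil \cite{Heil} gave a planar one which is mixing in the ergodic sense. See also \cite[Section~9]{BHT}. In these examples the walk is guided by larger and larger structures, which leave slowly decaying correlations in the environment. They leave open whether a fast enough decay, between finite windows or between boxes, forces deterministic behavior.

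We show that it does not when $d\ge3$. In Theorem \ref{t:main}, the environment on a set of height $r$ is \emph{independent} of the whole environment at distance more than $Kr(\log r)^K$. The walk is an arbitrarily small perturbation of a homogeneous biased walk. Nevertheless it can be made to choose its velocity at random among any number of values, or to have no asymptotic direction. Here the gap has to be somewhat larger than the height, whereas \cite{BHT,Allasia} decouple boxes that are taller than the gap. Theorem \ref{t:vertical} covers that hypothesis with a separate example.

The difficulty is that a uniformly elliptic walk can only remember something forever by traveling in wider and wider channels, as in \cite{BZZ}, and that such channels must now be locally undetectable. We never write a wide channel into the environment. We encode it in the connections of a network of narrower channels, and we split each connection into two random digits located at different heights. Either digit alone carries no information. This is the simplest case of secret sharing \cite{Shamir}. The idea of a hierarchy in which each level simulates a more reliable one comes from G\'acs' cellular automata \cite{Gacs}. To build the networks without a periodic grid, we use the finitely dependent coloring of Holroyd and Liggett \cite{HL}.

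\paragraph{Outline of the paper.}
Section \ref{s:framework} contains the model and the results, and Section \ref{s:tools} the tools. Theorem \ref{t:main} is proved in two parts: we build the environment and prove its independence property in Section \ref{s:construction}, then we study the walk in Section \ref{s:walk}. Theorem \ref{t:vertical} is proved in Section \ref{s:vertical}. Section \ref{s:open} states what remains open, and Section \ref{s:applications} gives the consequences for zero--one laws.

\paragraph{Conventions.}
\begin{itemize}[leftmargin=*]
\item Throughout, $d\ge3$, $o$ is the origin and $|\cdot|$ is the Euclidean norm. For $z=(x,t)\in\RR^{d-1}\times\RR$ we write $\pi_1(z)=x$ and call $\pi_2(z)=t$ the height of $z$. The slope of $z$ is $x/t$, and speaking of it implies $t>0$.
\item For $A\subseteq\RR^d$, we set $h(A)=\sup\pi_2(A)-\inf\pi_2(A)$, and $A^{(r)}$ is the closed $r$-neighborhood of $A$.
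\item Points are ordered by height, then lexicographically. This translation-invariant order breaks all ties.
\item The constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $d$ and on the parameters $p,\delta,\cV$ below.
\end{itemize}

\section{Framework}\label{s:framework}

\subsection{Environment}

Fix $\delta>0$. An \emph{environment} is a random field $\omega:\ZZ^d\to\{x\in\RR^{d-1}:|x|\le\delta\}$ whose law $\sP$ is invariant under the translations of $\ZZ^d$. The vector $\omega(z)$ will be the horizontal drift at $z$.

\begin{definition}\label{d:range}
An environment has \emph{almost linear range} if there is $K$ such that, for every $r\ge3$, the restrictions $\omega|_A$ and $\omega|_B$ are independent whenever $A,B\subseteq\ZZ^d$ satisfy
\[
h(A)\le r\qquad\text{and}\qquad \dist(A,B)\ge Kr(\log r)^K.
\]
\end{definition}

Both sets may be infinite, and they may be separated in any direction. For example, $A$ may be a ball and $B$ the complement of a larger ball.

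\begin{definition}\label{d:vertical}
An environment \emph{mixes superpolynomially in the vertical direction} if the following holds for all $\alpha,K>0$, with a constant $C=C(\alpha,K,\sP)$. For every $r\ge1$, two events determined by $\omega$ in two horizontal slabs of heights at most $r^K$, at distance at least $r$, have covariance at most $Cr^{-\alpha}$ in absolute value.
\end{definition}

This implies the $d$-dimensional version of the mixing assumption of \cite{Allasia}, and the discrete-time version of that of \cite{BHT}, for all size parameters and all exponents.

\subsection{Random walk}

We treat two sets of steps at once. In the static case $\mathbb S=\{\pm e_1,\dots,\pm e_d\}$. In the dynamic case, where height is time, $\mathbb S=\{e_d\pm e_i:i<d\}$. Let $p$ be a positive probability vector on $\mathbb S$, invariant under $(x,t)\mapsto(-x,t)$, such that
\[
m=\sum_{e\in\mathbb S}p(e)\pi_2(e)>0 .
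\]
We assume $\delta<\min p$. Under the quenched law $\PP^\omega_z$, the walk $Z_n=(X_n,Y_n)\in\ZZ^{d-1}\times\ZZ$ is the Markov chain started at $z$ which jumps from $y$ to $y+e$ with probability
\[
p(e)+\tfrac12\,\omega(y)\cdot\pi_1(e),\qquad e\in\mathbb S .
\]
The annealed law is $\PP=\int\PP^\omega_o\,\mathrm d\sP(\omega)$.

The walk is uniformly elliptic, and its mean step at $y$ is $(\omega(y),m)$. In every environment, $Y$ is the same homogeneous walk, with steps in $\{-1,0,1\}$ and drift $m$. The ballisticity and cut line assumptions of \cite{Allasia} concern only $Y$. By the criterion given there, they hold for instance when the probability of stepping up exceeds $1/2$.

Set $v=\delta/10$, and fix a finite set $\cV\subseteq\RR^{d-1}$ of at least two vectors, all of norm at most $v$.

\begin{theorem}\label{t:main}
For each of the following behaviors, there is an environment with finitely many values and almost linear range in which it occurs.
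\begin{enumerate}
\item $\PP$-almost surely $Z_n/n\to m(\nu,1)$ for a random $\nu\in\cV$, and $\nu$ takes every value in $\cV$ with positive probability.
\item $\PP$-almost surely, every $m(\nu,1)$ with $\nu\in\cV$ is an accumulation point of $Z_n/n$. In particular $Z_n/|Z_n|$ does not converge.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:vertical}
There is an environment which mixes superpolynomially in the vertical direction and for which, $\PP$-almost surely,
\[
\liminf_{n\to\infty}\frac{Z_n\cdot e_1}{n}\le-\frac\delta8
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac{Z_n\cdot e_1}{n}\ge\frac\delta8 .
\]
In particular $Z_n/|Z_n|$ does not converge.
\end{theorem}

In Section \ref{s:construction} we associate a finitely valued environment $\omega^\Pi$ with every permutation $\Pi$ of $\cV$. Theorem \ref{t:main} follows from the next two lemmas, applied to the identity and to a cyclic permutation.

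\begin{lemma}\label{l:independence}
The environment $\omega^\Pi$ has almost linear range.
\end{lemma}

For a cycle $O\subseteq\cV$ of $\Pi$, let $\mathcal E_O$ be the event that the set of accumulation points of $Z_n/n$ contains $\{m(\nu,1):\nu\in O\}$ and is contained in its convex hull.

\begin{lemma}\label{l:directions}
In the environment $\omega^\Pi$, we have $\PP(\bigcup_O\mathcal E_O)=1$, and $\PP(\mathcal E_O)>0$ for every cycle $O$.
\end{lemma}

\section{Key properties and tools}\label{s:tools}

\subsection{A drift estimate}

\begin{lemma}\label{l:drift}
Let $\lambda\in(0,1)$ and $C_0>0$. Let $(\Phi_n)$ be a nonnegative adapted process, with $\Phi_0$ deterministic and $|\Phi_{n+1}-\Phi_n|\le2$, and let $\tau$ be a stopping time. Suppose that the conditional mean of $\Phi_{n+1}-\Phi_n$ is at most $-\lambda/2$ on $\{n<\tau,\ \Phi_n\ge C_0\}$. Then, for all $n,r\ge0$,
\[
\PP\bigl(n\le\tau,\ \Phi_n>(\Phi_0-\lambda n/4)_++r\bigr)\le Ce^{-cr},
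\]
where $c$ and $C$ depend only on $\lambda$ and $C_0$.
\end{lemma}

\begin{proof}
Let $\mu=\lambda/16$ and $a_n=\mathbb E[e^{\mu\Phi_n};\,n\le\tau]$. The bound $e^x\le1+x+x^2$ on $[-1,1]$ gives $a_{n+1}\le e^{-\mu\lambda/4}a_n+e^{\mu(C_0+2)}$. Hence $a_n\le e^{\mu(\Phi_0-\lambda n/4)}+C$, and we apply Markov's inequality.
\end{proof}

\subsection{Scales}

Levels are indexed by integers $k\ge k_0$. The integer $k_0$ is large, and inequalities that hold for all large $k$ are used without comment. Let
\[
a=15d,\qquad \eta_k=k^{-2},\qquad R_k=(k!)^{24a},\qquad q_k=\eta_k^{-2d-1}.
\]
One step of the network of level $k$ will have height about $R_k$. The other lengths, in decreasing order, are as follows.
\[
\begin{array}{ll}
g_k=\eta_kR_k&\text{gap between the two digits that encode a step,}\\
s_k=\eta_k^2R_k&\text{spacing of the sites,}\\
\theta_k=\eta_k^aR_k&\text{margin of general position,}\\
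\rho_k=\eta_k^{4a}R_k&\text{size of a junction,}\\
w_k=\eta_k^{7a}R_k&\text{width of a channel,}\\
R_{k-1}=\eta_k^{12a}R_k&\text{step of the previous level.}
\end{array}
\]
We omit the index when only one level is involved.

\subsection{General position}

A set of at most four points is \emph{generic} if its diameter is at most $30R$ and it can be enumerated so that each point is at distance at least $\theta$ from the affine span of the earlier ones.

\begin{lemma}\label{l:generic}
Let $W\neq W'$ be two segments whose endpoints form a generic set, and let $0\le r\le\eta^{3a+1}R$. If a point $z$ is within distance $r$ of both, then they have a common endpoint $Q$, and $|z-Q|\le C\eta^{-2a}r$.
\end{lemma}

\begin{proof}
Four distinct endpoints would span a parallelepiped of volume at least $\theta^3$. This volume is at most $(30R)^2\dist(W,W')$, which would give $\dist(W,W')\ge\eta^{3a}R/900>2r$. So there are three endpoints, and they span a parallelogram of area at least $\theta^2$. The sine of the angle at $Q$ is thus at least $\eta^{2a}/900$. A point of $W$ within $2r$ of $W'$ is then within $C\eta^{-2a}r$ of $Q$.
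\end{proof}

\subsection{Finitely dependent frames}

A random field is $r$-dependent if its restrictions to any two sets at distance more than $r$ are independent. We use the following result \cite[Theorem~1]{HL}: \emph{there is a stationary $1$-dependent process on $\ZZ$, with values in $\{1,2,3,4\}$, whose consecutive values are almost surely different.} The passage from this process to other graphs and to nets follows ideas of \cite{HL,HSW,Timar}. We give the details because we need the range.

\begin{lemma}\label{l:labels}
Let $\cS\subseteq\ZZ^d$ be a stationary $r$-dependent random set whose points are at least $\ell$ apart, and let $K\ge1$. There is a random labeling of $\cS$, with a number of labels depending only on $K$ and $d$, such that distinct points within distance $K\ell$ have different labels. The labeled set is stationary and $(r+2K\ell)$-dependent.
\end{lemma}

\begin{proof}
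Join points within distance $K\ell$, and orient each edge towards the later point. The degrees are bounded in terms of $K$ and $d$. An edge $(y,y')$ has type $(i,j)$ if $y'$ is the $i$-th out-neighbor of $y$ and $y$ is the $j$-th in-neighbor of $y'$. The edges of one type split $\cS$ into directed paths, possibly infinite or reduced to a point. Given $\cS$, put an independent copy of the Holroyd--Liggett process on every path of every type. Label each point by the list of its values, one for each type. Neighbors get different labels.

By $1$-dependence, the labels on two sets at distance more than $K\ell$ are conditionally independent given $\cS$. By $1$-dependence and stationarity, the conditional law of the labels on a set $A$ depends only on $\cS\cap A$ and on the types of the edges inside $A$. These are determined by $\cS\cap A^{(K\ell)}$, which gives the range.
\end{proof}

\begin{proposition}\label{p:frame}
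For every $k$ there is a stationary $CR_k$-dependent random structure $\cN_k$, called the frame, with the following properties.
\begin{enumerate}
\item It contains a set of \emph{sites} in $\ZZ^d$, at least $s$ apart, and every point of $\RR^d$ is within $5s$ of a site.
\item To each site $y$ and each $\nu\in\cV$ are attached $2q+1$ points of $\ZZ^d$, called \emph{nodes}. One is a \emph{port} $P$ of \emph{color} $\nu$, within $s$ of $y$. The others are $P^{j,i}$, for $j\in\{1,2\}$ and $i\in\ZZ/q\ZZ$, and $P^{j,i}$ is within $s$ of $y+jg(\nu,1)$.
\item All nodes are distinct, and every set of at most four nodes of diameter at most $30R$ is generic.
\end{enumerate}
\end{proposition}

We record all data at the sites, in relative coordinates. A frame is thus a field on $\ZZ^d$ with finitely many values.

\begin{proof}
Let $\cS_0=\ZZ^d$. Given $\cS_{j-1}$, whose points are at least $2^{j-1}$ apart, label it by Lemma \ref{l:labels} with $K=2$. Go through the labels in order, and keep a point unless a point already kept is at distance less than $2^j$. This defines $\cS_j$. The number of labels is bounded, so the range of dependence increases by at most $C2^j$. The covering radius increases by at most $2^j$. Stopping when $s\le2^j<2s$ gives a $Cs$-dependent set of sites satisfying the first property.

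Take an independent set constructed in the same way with $R$ in place of $s$, call its points centers, and label it with $K=50$. Assign each site to the nearest center. Go through the labels in order. Each center places the nodes of its sites one at a time, in a fixed order. A node is put at the first lattice point of its prescribed ball of radius $s$ which is at distance at least $\theta$ from all affine spans of at most three nodes already placed within $30R$ of that ball.

Such a point exists. A ball of radius $100R$ contains at most $N=C\eta^{-4d-1}$ nodes. Each span lies in a hyperplane because $d\ge3$. The proportion of forbidden points is therefore at most
\begin{equation}\label{e:count}
CN^3\theta/s\le C\eta^{3d-5}<\eta .
\end{equation}
Centers with the same label are too far apart to interact. So the third property holds, with the nodes enumerated in order of placement. There is a bounded number of rounds, each of range $CR$, and the result is $CR$-dependent.
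\end{proof}

For $\nu\in\cV$ we define the cone
\[
\cK_k(\nu)=\{(x,t):\|x-\nu t\|_\infty\le\eta_kt\}.
\]
It is the intersection of $2(d-1)$ half-spaces $\{\psi\ge0\}$, where the $\psi$ are linear forms of norm $1$. Let $G_k$ be the event that:
\begin{itemize}[leftmargin=*]
\item $o$ is at distance at least $\theta$ from every affine span of at most three nodes of norm at most $15R$;
\item $|\psi(Q)|\ge\theta$ for every port $Q$ with $|Q|\le15R$, and every form $\psi$ defining one of the cones $\cK_k(\nu)$.
\end{itemize}
In any frame, the lattice points $z$ with $|z|\le R$ at which the translate of $G_k$ fails lie within $\theta$ of one of $CN^3$ hyperplanes. Stationarity and \eqref{e:count} give
\begin{equation}\label{e:G}
\sP(G_k^c)\le\eta_k .
\end{equation}

\section{The environment}\label{s:construction}

\subsection{Ideas of the construction}

On each frame we draw a network $\Gamma_k$ of upward segments, along which every port leads to a port of the same color, its successor. The successors can be prescribed freely within a range of slopes. We prescribe them so that paths of $\Gamma_k$ are attracted by $\Gamma_{k+1}$ and then follow it. Until it is attracted, a path of color $\nu$ moves with slope close to $\nu$ towards a port of the next level, of color $\Pi(\nu)$. The drift $\omega$ only has to attract the walk to $\Gamma_{k_0}$.

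\subsection{Networks}

Let $\sigma_k=2v+20\sum_{j\ge k}\eta_j$, so that $\sigma_k\le3v<1/10$. A port $P'$ of level $k$ is a \emph{candidate} for a port $P$ of the same level and color if
\begin{equation}\label{e:candidate}
|P'-P-R_k(u,1)|\le2g_k\quad\text{for some }|u|\le\sigma_{k+1}.
\end{equation}
There is at least one candidate, and there are at most $C\eta^{-2d}\le q$. List them in order as $P^{3,i}$, $i\in\ZZ/q\ZZ$, repeating the last one if necessary.

Suppose that every port has two digits $\xi_P,\xi'_P\in\ZZ/q\ZZ$. The \emph{wires} attached to $P$ are segments of three kinds:
\[
[P,P^{1,\xi_P}],\qquad [P^{1,i},P^{2,i}]\ \text{ for all }i,\qquad [P^{2,i},P^{3,i+\xi'_P}]\ \text{ for all }i.
\]
The network $\Gamma_k$ is the union of all wires of level $k$. We set $f_k(z)=\dist(z,\Gamma_k)$, and note that $f_k\le6s_k$.

The displacement along a wire of the first two kinds is within $2s$ of $g(\nu,1)$. Along a wire of the third kind, it is within $5g$ of $R(u,1)$, with $u$ as in \eqref{e:candidate}. Hence every wire has height at least $g/2$, length at most $2R$, and slope of norm at most $\sigma_k$.

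Each node is the lower end of exactly one wire. By Lemma \ref{l:generic}, wires meet only at common endpoints. So each point of $\Gamma_k$ is the start of a unique infinite upward path in $\Gamma_k$, which we call its \emph{route}. From any of its points, a route reaches a new port within length $2R$. After $P$, the next port is the \emph{successor}
\begin{equation}\label{e:successor}
P^+=P^{3,\xi_P+\xi'_P}.
\end{equation}

\subsection{Steering}\label{ss:steering}

Given $\cN_k$, $\cN_{k+1}$ and $\Gamma_{k+1}$, we now prescribe the successor of a port $P$ of level $k$ and color $\nu$. We first define a \emph{guide} and a point $\zeta$ on it.
\begin{itemize}[leftmargin=*]
\item If $f_{k+1}(P)\le w_{k+1}/2$, we say that $P$ is \emph{captured}. Then $\zeta$ is the point of $\Gamma_{k+1}$ nearest to $P$, and the guide is the route of $\zeta$.
\item Otherwise $P$ is \emph{free}. Its \emph{target} $Q$ is the first port of level $k+1$ and color $\Pi(\nu)$ in $P+\cK_{k+1}(\nu)$. Cut $\{u:\|u-\nu\|_\infty\le\eta_{k+1}\}$ into closed cubes of side $\beta=\eta_{k+1}^{4a}$, listed in a fixed order. The \emph{cube of $P$} is the first one containing the slope of $Q-P$. The guide is the line through $Q$ whose slope is the center of this cube, and $\zeta$ is the point of the guide at the height of $P$.
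\end{itemize}
The cone $\cK_{k+1}(\nu)$ contains the ball of radius $6s_{k+1}$ around $\frac12R_{k+1}(\nu,1)$. So the target exists and is at most $R_{k+1}$ higher than $P$. As $P$ is free and $Q\in\Gamma_{k+1}$, we have
\begin{equation}\label{e:target}
w_{k+1}/4\le\pi_2(Q-P)\le R_{k+1}.
\end{equation}

In both cases, let $\zeta'$ be the point of the guide which is $R_k$ higher than $\zeta$. For a vector $\Delta$, write $[\Delta]=(1-g_k/|\Delta|)_+\Delta$, with $[0]=0$. We prescribe $P^+$ to be the port of level $k$ and color $\nu$ nearest to $\zeta'+[P-\zeta]$. Thus
\begin{equation}\label{e:steer}
\bigl|P^+-\zeta'-[P-\zeta]\bigr|\le6s_k .
\end{equation}
This gives $|P^+-P-(\zeta'-\zeta)|\le2g_k$. The slopes of the guide have norm at most $\sigma_{k+1}$, so $P^+$ is a candidate. Let $i_P$ be its first index in the list. By \eqref{e:successor}, the prescription is realized as soon as
\begin{equation}\label{e:digits}
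\xi_P+\xi'_P=i_P .
\end{equation}

\subsection{Complete construction}

Take independent frames $\cN_k$. Independently, take independent uniform digits in $\ZZ/q_k\ZZ$ indexed by $(k,y,\nu)$, where $y\in\ZZ^d$. When $y$ is a site of level $k$, this digit is $\xi_P$ for the corresponding port. The frame and these digits are the \emph{input} of level $k$.

In the system \emph{truncated at $n$}, we set $\xi'_P=0$ at all levels $k\ge n$, and define $\xi'_P$ by \eqref{e:digits} at levels $n-1,\dots,k_0$, in this order. The configuration belongs to a countable product of finite sets, so its law converges along a subsequence as $n\to\infty$. We work under such a limit. It is stationary, and its inputs have the original law. It satisfies \eqref{e:digits} at every port, since each of these relations involves finitely many coordinates.

It remains to define the drift. Let $\lambda=mv$. For $z\in\ZZ^d$, let $\zeta$ be the nearest point of $\Gamma_{k_0}$. Let $\mathbf n=(z-\zeta)/|z-\zeta|$, or $\mathbf n=0$ if $z=\zeta$. Let $\zeta'$ be the point of the route of $\zeta$ which is higher by $m+\lambda\pi_2(\mathbf n)\in(0,2m)$. We define $\omega=\omega^\Pi$ by
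\begin{equation}\label{e:omega}
(\omega(z),m)=\zeta'-\zeta-\lambda\mathbf n .
\end{equation}
Then $|\omega(z)|\le7v\le\delta$. Moreover $\omega(z)$ is determined by the part of $\Gamma_{k_0}$ within $7s_{k_0}$ of $z$, so it takes finitely many values.

\subsection{Independence: proof of Lemma \ref{l:independence}}

We show that, for every $k\ge k_0$,
\begin{equation}\label{e:indep}
\omega|_A\text{ and }\omega|_B\text{ are independent if }h(A)\le g_k/2\text{ and }\dist(A,B)\ge CR_k .
\end{equation}
It suffices to treat finite sets, and therefore to work in a system truncated at some $n>k$.

\paragraph{Locality.}
By Section \ref{ss:steering}, for any set $D$, the set $\Gamma_j\cap D$ is determined by
\begin{equation}\label{e:local}
\text{the input of level $j$ on }D^{(CR_j)},\qquad \cN_{j+1}\text{ on }D^{(CR_{j+1})},\qquad \Gamma_{j+1}\cap D^{(w_{j+1})}.
\end{equation}
We iterate this, noting that $7s_{k_0}+\sum_{k_0<j\le k}w_j\le g_k/10$. It follows that $\omega|_A$ is determined by the inputs of levels below $k$ on $A^{(CR_k)}$, the frame $\cN_k$ on the same set, and $\Gamma_k\cap A'$, where $A'=A^{(g_k/10)}$.

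\paragraph{Only one digit is visible.}
We have $h(A')\le0.7g_k$. Call a site $y$ of level $k$ \emph{low} if $\pi_2(y)+1.1g_k<\inf\pi_2(A')$. Whatever the digits, its wires of the first kind lie at heights at most $\pi_2(y)+g_k+s_k$, and those of the third kind at heights at least $\pi_2(y)+2g_k-s_k$. The former miss $A'$ if $y$ is low. The latter miss $A'$ if $y$ is not low.

Define a new array $\tilde\xi$ at level $k$ by replacing $\xi_P$ with $\xi'_P=i_P-\xi_P$ at the low sites. Then $\Gamma_k\cap A'$ is determined by $\cN_k$ and $\tilde\xi$ on $A^{(CR_k)}$. The indices $i_P$ are functions of $\cN_k$ and of the inputs of higher levels. Hence $\tilde\xi$ is again i.i.d.\ uniform, and it is independent of $\cN_k$ and of the inputs of all other levels. We use it in the input of level $k$ in place of $\xi$. Property \eqref{e:local} still holds, because $\xi_P$ can be recovered from $\tilde\xi_P$ and $i_P$.

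\paragraph{Conclusion.}
Now $\omega|_A$ is a function of the inputs of levels at most $k$ on $A^{(CR_k)}$. By \eqref{e:local}, $\omega|_B$ is a function of the inputs of levels at most $k$ on $B^{(CR_k)}$ and of the inputs of levels above $k$. The levels are independent, and the input of level $j$ is $CR_j$-dependent. This proves \eqref{e:indep}.

Given $r\ge3$, take the least $k\ge k_0$ with $r\le g_k/2$. If $k>k_0$, then $r>g_{k-1}/2$, so $k\le C\log r$ and $R_k\le2k^{24a+2}r$. The lemma follows, with $K$ depending on $k_0$. \qed

\section{Limiting directions: proof of Lemma \ref{l:directions}}\label{s:walk}

We first describe the routes, then show that the walk follows them at every level, and finally track the colors from one level to the next. Until Section \ref{ss:final}, a realization of the construction is fixed.

\subsection{Attraction by the next level}

\begin{lemma}\label{l:routes}
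Let $\gamma$ be a route of level $k$, starting at $z$.
\begin{enumerate}
\item If $P$ is a free port of $\gamma$ with target $Q$, then the slope of $Q-P^+$ is in the interior of the cube of $P$.
\item If a port of $\gamma$ is captured, then $f_{k+1}\le w_{k+1}/2+2R_k$ on $\gamma$ from this port on.
\item Some port of $\gamma$ is captured, and $f_{k+1}\le3R_k$ at all points of $\gamma$ of height at least $\pi_2(z)+3R_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, let $H=\pi_2(Q-P)$ and $H'=\pi_2(Q-P^+)$. By \eqref{e:target}, $H'\ge H-2R_k\ge w_{k+1}/8$. The vector $P-\zeta$ is horizontal, with sup norm at most $\beta H/2$. By \eqref{e:steer}, the horizontal offset of $P^+$ from the guide has sup norm at most
\[
\bigl(\beta H/2-g_k/\sqrt d\bigr)_++12s_k .
\]
This is less than $\beta H'/2$, as required, because $\beta R_k+12s_k<g_k/\sqrt d$ and $12s_k<\beta w_{k+1}/16$.

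If $P$ is captured, then $\zeta'\in\Gamma_{k+1}$, and \eqref{e:steer} gives
\begin{equation}\label{e:contract}
f_{k+1}(P^+)\le(f_{k+1}(P)-g_k)_++6s_k .
\end{equation}
So $P^+$ is captured too, which proves the second point.

By the first point, the height of the target does not increase as long as the ports are free. A free port is lower than its target. By \eqref{e:target}, some port of height at most $\pi_2(z)+R_{k+1}+4R_k$ is therefore captured. By \eqref{e:contract}, after at most $w_{k+1}/g_k+1$ more steps, all ports satisfy $f_{k+1}\le g_k$. These steps have total height at most $2w_{k+1}/\eta_k+2R_k\le R_{k+1}$. This proves the third point.
\end{proof}

\subsection{Shadowing}

A path that stays near the network and does not go far down cannot change routes.

\begin{lemma}\label{l:shadow}
Let $(z_n)_{n_1\le n\le n_2}$ be a path with steps in $\mathbb S$. Suppose that $f_k(z_n)\le w_k$ for all $n$, and that $\pi_2(z_{n'})\ge\pi_2(z_n)-2w_k$ for all $n\le n'$. Let $W$ be a wire of level $k$ within $w_k$ of $z_{n_1}$, and let $\gamma$ be the route that begins with $W$. Then $\dist(z_n,\gamma)\le3\rho_k$ for all $n$.
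\end{lemma}

\begin{proof}
Choose wires $W_n$ within $w$ of $z_n$, with $W_{n_1}=W$. We show by induction that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $W_n$ is part of $\gamma$;
\item the upper end $Q$ of $W_n$ lies on $\gamma$, and the path has been within $\rho$ of $Q$ at some time up to $n$.
\end{enumerate}
In case (b), the point of $W_n$ nearest to $z_n$ is at most $\rho+3w$ lower than $Q$, so $|z_n-Q|\le3\rho$. Either case thus gives the desired bound.

Suppose $W_{n+1}\neq W_n$. Both wires are within $w+2$ of $z_n$. By Lemma \ref{l:generic}, they have a common endpoint $Q'$ within $\rho$ of $z_n$. In case (a), $Q'\in\gamma$. In case (b), $|Q-Q'|\le4\rho<g/2$, so $Q'=Q\in\gamma$. If $Q'$ is the lower end of $W_{n+1}$, then (a) holds at time $n+1$. Otherwise (b) does.
\end{proof}

Let $T_k=\lceil20R_k/m\rceil$. The assumption on heights will be provided by the event
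\[
E_k=\bigl\{|Y_n-Y_0-mn|\le w_k\text{ for all }n\le2T_{k+1}\bigr\}.
\]
By the maximal form of Hoeffding's inequality, $\PP^\omega_z(E_k^c)\le2\exp(-w_k^2/(4T_{k+1}))\le e^{-2k}$.

\subsection{Error correction}

The walk occasionally leaves $\Gamma_k$. The point of the next proof is that one such excursion does not take it away from $\Gamma_{k+1}$.

\begin{proposition}\label{p:lock}
For every $k\ge k_0$ and every $z\in\ZZ^d$,
\[
\PP^\omega_z\bigl(f_k(Z_n)>w_k\text{ for some }n\in[T_k,2T_k]\bigr)\le e^{-k}.
\]
If $k=k_0$ and $z\in\Gamma_{k_0}$, the same bound holds for the interval $[0,2T_k]$.
\end{proposition}

\begin{proof}
\textbf{Base case.} Write $f=f_{k_0}$. With the notation of \eqref{e:omega}, if $f(z)>0$ and $e\in\mathbb S$, then
\[
f(z+e)\le|z+e-\zeta'|\le f(z)+\mathbf n\cdot(e-\zeta'+\zeta)+C/f(z).
\]
The middle term has mean $-\lambda$. So Lemma \ref{l:drift} applies to $f(Z_n)$, with $\tau=\infty$. Since $f\le6s_{k_0}\le\lambda T_{k_0}/4$, both probabilities are at most $CT_{k_0}e^{-cw_{k_0}}\le e^{-k_0}$.

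\textbf{Induction step.} Let $J=\lceil2T_{k+1}/T_k\rceil\le Ck^{24a}$. For $1\le j\le J$, say that block $j$ fails if $f_k(Z_n)>w_k$ for some $n\in[jT_k,(j+1)T_k]$. Given the walk up to time $(j-1)T_k$, this has probability at most $e^{-k}$. Two given nonadjacent blocks thus both fail with probability at most $e^{-2k}$.

We discard an event of probability at most $(J^2+1)e^{-2k}\le e^{-k-1}$. Then $E_k$ occurs, and there are $n'<n''\le n'+3T_k$ such that $f_k(Z_n)\le w_k$ at all times of $[T_k,2T_{k+1}]$ outside $(n',n'')$.

Consider one of the at most two remaining intervals, and let $n_1$ be its first time. By Lemma \ref{l:shadow}, during this interval the walk stays within $3\rho_k$ of a route that starts within $3R_k$ of $Z_{n_1}$. After $T_{k+1}/4$ steps, it has climbed at least $4R_{k+1}$. Lemma \ref{l:routes}(3) gives
\begin{equation}\label{e:deep}
f_{k+1}(Z_n)\le4R_k\quad\text{for all $n\ge n_1+T_{k+1}/4$ in the interval.}
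\end{equation}
If $n''\le3T_{k+1}/4$, we apply \eqref{e:deep} to the second interval, and we are done.

Otherwise $n'\ge T_{k+1}/2$, and \eqref{e:deep} applies to the first interval from time $T_{k+1}/2$ on. Up to time $n''$ we then have $f_{k+1}(Z_n)\le4R_k+6T_k\le CR_k$. On the route followed during the second interval, $f_{k+1}\le CR_k$ up to the first port, which is therefore captured. By Lemma \ref{l:routes}(2), $f_{k+1}(Z_n)\le w_{k+1}$ until time $2T_{k+1}$.
\end{proof}

\subsection{Transmission of the color}

A route could be captured by a wire that it meets on the way to its target. On $G_{k+1}$, this does not happen to routes starting near the origin.

\begin{lemma}\label{l:color}
Assume that $G_{k+1}$ occurs. Let $P$ be a port of level $k$ and color $\nu$ with $|P|\le3T_k$, and let $P'$ be the first captured port of its route. There is a port $Q\in\cK_{k+1}(\nu)$, of level $k+1$ and color $\Pi(\nu)$, such that
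\[
\theta_{k+1}\le|Q|\le2R_{k+1},\qquad |P'-Q|\le\eta_{k+1}|Q|,
\]
and $P'$ is within $w_{k+1}/2$ of a wire of level $k+1$ with endpoint $Q$. The wires between $P$ and $P'$ have slopes within $C\eta_k$ of $\nu$.
\end{lemma}

\begin{proof}
Symbols without an index refer to level $k+1$, and $\cK=\cK_{k+1}(\nu)$. Let $Q$ be the first port of color $\Pi(\nu)$ in $\cK$. As in \eqref{e:target}, $\pi_2(Q)\le R$, so $|Q|\le2R$. By $G_{k+1}$, every form $\psi$ defining $\cK$ satisfies $\psi(Q)\ge\theta$. Hence $|Q|\ge\theta$, and $Q\in P+\cK$ because $|P|\le\rho<\theta$. Let $D$ be the first cube containing the slope of $Q-P$.

Consider a port $z$ of the route such that the slope of $Q-z$ lies in $D$. It is within $C\beta R=C\rho$ of $[P,Q]$, hence within $C\rho$ of $[o,Q]$. If $z$ is free, we claim that its target is $Q$. Any other target $Q'$ would precede $Q$. It would therefore lie outside $\cK$ and have norm at most $15R$. By $G_{k+1}$, one of the forms would satisfy $\psi(Q')\le-\theta$. But $\psi\ge0$ on $[o,Q]$, so $\psi(z)\ge-C\rho$. Thus $\psi(Q'-z)<0$, which contradicts $Q'\in z+\cK$.

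By induction and Lemma \ref{l:routes}(1), all ports before $P'$ have target $Q$ and cube $D$, and the slope of $Q-P'$ lies in $D$. So $P'$ is within $C\rho$ of $[o,Q]$. It is also within $w/2$ of a wire $W$. By $G_{k+1}$, the origin is not a node, and the endpoints of $W$ and $[o,Q]$ form a generic set. Lemma \ref{l:generic} shows that $Q$ is an endpoint of $W$ and that
\[
|P'-Q|\le C\eta^{-2a}\rho=C\eta^a\theta\le\eta|Q| .
\]
Finally, the guide of a free port has slope within $C\eta_k$ of $\nu$. The last claim follows from \eqref{e:steer} and the positions of the nodes.
\end{proof}

\subsection{Final proof of Lemma \ref{l:directions}}\label{ss:final}

The walk now starts at $o$. Let $F_k$ be the event that $E_k$ occurs and $f_k(Z_n)\le w_k$ for all $n\in[T_k,2T_{k+1}]$. By Proposition \ref{p:lock},
\begin{equation}\label{e:F}
\PP^\omega_o(F_k^c)\le Ck^{24a}e^{-k}.
\end{equation}
By \eqref{e:G}, \eqref{e:F} and the Borel--Cantelli lemma, almost surely there is $k_1$ such that $F_k$ and $G_{k+1}$ occur for all $k\ge k_1$.

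An \emph{anchor} of level $k$ consists of a port $P_k$ of that level with $|P_k|\le3T_k$ and a time $n_k\le T_k$, such that during $[n_k,2T_{k+1}]$ the walk stays within $3\rho_k$ of a route $\gamma_k$ through $P_k$. By $F_{k_1}$ and Lemma \ref{l:shadow}, there is an anchor of level $k_1$, with $n_{k_1}=T_{k_1}$.

Given an anchor of level $k\ge k_1$, apply Lemma \ref{l:color} to $P_k$. Let $P_{k+1}=Q$, and let $n_{k+1}$ be the first time at which $Y_n=\pi_2(P')$. This height lies in $[\theta_{k+1}/3,3R_{k+1}]$, so by $E_k$,
\[
T_k\le\theta_{k+1}/3\le n_{k+1}\le T_{k+1}.
\]
Thus $|Z_{n_{k+1}}-P'|\le C\rho_k$, and $Z_{n_{k+1}}$ is within $w_{k+1}$ of a wire with endpoint $P_{k+1}$. During $[n_{k+1},2T_{k+1}]$, again by $E_k$, the walk is within $C\rho_k$ of the part of $\gamma_k$ above $P'$. Lemma \ref{l:routes}(2) gives $f_{k+1}(Z_n)\le w_{k+1}$ on this interval, and $F_{k+1}$ extends the bound up to time $2T_{k+2}$. By Lemma \ref{l:shadow}, $(P_{k+1},n_{k+1})$ is an anchor.

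Let $\nu_k$ be the color of $P_k$, so that $\nu_{k+1}=\Pi(\nu_k)$. For $k>k_1$ we have $P_k\in\cK_k(\nu_{k-1})$. As $k\to\infty$, we also have $|Z_{n_k}-P_k|=o(n_k)$ and $\rho_k=o(n_k)$. Between the heights $\pi_2(P_k)$ and $Y_{n_{k+1}}$, the slope of $\gamma_k$ is $\nu_k+o(1)$. Since $Y_n=mn+o(n)$, we obtain
\[
X_n=m\,n_k\,\nu_{k-1}+m\,(n-n_k)\,\nu_k+o(n),\qquad n_k\le n\le n_{k+1}.
\]
Hence $\mathcal E_O$ occurs for the cycle $O$ containing $\nu_{k_1}$.

Finally, fix $\nu\in\cV$. By stationarity, $o$ is a port of level $k_0$ and color $\nu$ with positive probability. This event is independent of $\bigcap_{k>k_0}G_k$, which has probability at least $1/2$. Suppose both occur. By \eqref{e:F} and the last statement of Proposition \ref{p:lock}, with quenched probability at least $1/2$, all the $F_k$ occur and $f_{k_0}(Z_n)\le w_{k_0}$ for $n\le T_{k_0}$. Then $(o,0)$ is an anchor of level $k_0$, and $\mathcal E_O$ occurs for the cycle containing $\nu$. \qed

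\section{Vertical mixing: proof of Theorem \ref{t:vertical}}\label{s:vertical}

This section uses only Lemma \ref{l:drift} from what precedes. The second coordinate of the walk is held in one of a periodic family of lanes, and the parity of the lane determines the drift along $e_1$. At rare heights, the walk is pushed into a sparser family of lanes. A common random shift of all lanes provides the mixing.

\subsection{Construction}

In this section $\lambda=\delta/4$, and $L\ge1/\lambda$ is a fixed integer. Let $b_0$ be a large odd integer, and set
\[
V_k=b_k^{k+3},\qquad N_k=V_k^3,\qquad b_{k+1}=V_k^4,\qquad \varepsilon_k=\exp(-b_k^{1/10}).
\]
Since $b_k\ge b_0^{12^k}$, the sum $\sum_kN_{k+1}\varepsilon_k$ tends to $0$ as $b_0\to\infty$. We use three independent ingredients.
\begin{itemize}[leftmargin=*]
\item $(S_t)_{t\in\ZZ}$ has $S_0=0$ and i.i.d.\ increments uniform on $\{0,1/L\}$. We set $U(z)=z\cdot e_2-S_{\pi_2(z)}$.
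\item $\phi_k$ is uniform on $L^{-1}\ZZ/2b_k\ZZ$, with $\phi_{k+1}\equiv\phi_k$ modulo $2b_k$. The sets $\Lambda_k=\phi_k+b_k\ZZ$ decrease with $k$. We define $\chi(\phi_k+jb_k)=(-1)^j$, which is consistent because $b_{k+1}/b_k$ is odd.
\item For each $k\ge1$, mark each height independently with probability $1/V_k$. The interval $[t,t+b_k^2)$ is a \emph{$k$-window} if the distance from $t$ to the last such mark at or below $t$ is a multiple of $V_k^2$, possibly zero.
\end{itemize}
Every interval of length $2V_k^2$ contains a $k$-window. A given height lies in a $k$-window with probability at most $b_k^2(V_k^{-1}+e^{-V_k})\le2b_k^{-k-1}$. Let $\kappa(t)$ be the largest $k$ such that $t$ lies in a $k$-window, or $0$ if there is none. It is almost surely finite, and
\begin{equation}\label{e:kappa}
\sP(\kappa(t)>k)\le Cb_{k+1}^{-k-2}.
\end{equation}

Let $u_k(z)$ be the point of $\Lambda_k$ nearest to $U(z)$. For $z$ of height $t$, the first two coordinates of $\omega(z)$ are
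\[
\lambda\chi(u_0(z))\qquad\text{and}\qquad
\sum_{e\in\mathbb S}p(e)\bigl(S_{t+\pi_2(e)}-S_t\bigr)+\lambda\sgn\bigl(u_{\kappa(t)}(z)-U(z)\bigr),
\]
and the others are $0$. This field is stationary, and $|\omega|\le\delta$. The process $U_n=U(Z_n)$ has increments bounded by $2$, and drift $\lambda$ towards the nearest point of $\Lambda_{\kappa(Y_n)}$.

\subsection{Mixing}

Take two slabs as in Definition \ref{d:vertical}, with $r$ large. Let $k$ be the largest index with $b_k\le r^{1/4}$, so that $k\to\infty$ as $r\to\infty$. Delete all $j$-windows with $j>k$. For $j\le k$, delete those whose starting height is at distance at least $r/4$ from the last mark. Such a distance is also at least $V_j^2$, hence at least $V_j\sqrt r/2$. By \eqref{e:kappa}, the deletions change the environment in the slabs with probability at most
\[
Cr^{K-(k+2)/4}+Ckr^{K+1}e^{-\sqrt r/2},
\]
which decays faster than any power of $r$.

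After the deletions, $\kappa$ is $r/2$-dependent. The environment in a slab is determined by $\kappa$ there, the increments of $S$ adjacent to its heights, and the phase $\phi_k+S_t$ modulo $2b_k$ at its lowest height. Condition on all these data except the upper phase. This phase is then distributed as the position, after at least $r-2$ steps, of a walk with steps uniform on $\{0,1\}$ on a cycle of length $M=2Lb_k\le Cr^{1/4}$. The nontrivial eigenvalues of that walk have modulus at most $\cos(\pi/M)$. So the phase is within $Cre^{-c\sqrt r}$ of uniform in total variation. This proves the mixing property.

\subsection{Error correction}

Fix a realization. Let $\PP^k_z$ be the quenched law obtained by replacing $\kappa$ with $\min(\kappa,k)$, and let $d_k(n)=\dist(U_n,\Lambda_k)$.

\begin{lemma}\label{l:lanes}
For all $k\ge0$ and $z\in\ZZ^d$, with $\PP^k_z$-probability at least $1-\varepsilon_k$,
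\[
d_k(n)\le d_k(0)+b_k/5\ \text{ for }n\le N_k,\qquad d_k(n)\le b_k/5\ \text{ for }N_k\le n\le2N_k .
\]
\end{lemma}

\begin{proof}
For $k=0$ this follows from Lemma \ref{l:drift}. Assume it for $k$, and write $b=b_{k+1}$ and $N=N_{k+1}$. A height is \emph{hot} if $\kappa>k$ there, and \emph{cold} otherwise. A time $n$ is hot or cold according to $Y_n$. We claim that, with $\PP^{k+1}_z$-probability at least $1-\varepsilon_{k+1}$, the following hold for all $n\le n'\le2N$:
\begin{enumerate}[label=(\alph*)]
\item if $n'-n\ge N_k$, then $Y_{n'}-Y_n\ge m(n'-n)/2$;
\item if all times in $[n,n')$ are hot, then $d_{k+1}(n')\le(d_{k+1}(n)-\lambda(n'-n)/4)_++b/40$;
\item if all times in $[n,n')$ are cold, then $|U_{n'}-U_n|\le b/40$.
\end{enumerate}
Note that $N_k=b^{3/4}$. By Hoeffding's inequality and Lemma \ref{l:drift}, (a) or (b) fails with probability at most $CN^2\exp(-cb^{3/4})$.

For (c), the walk evolves as under $\PP^k$ from time $n$ until the next hot time. Under $\PP^k$, say that block $j\in[1,2N]$ fails if $d_k>b_k/5$ at some time of $[jN_k,(j+1)N_k]$. Let $J=\lceil b^{1/8}\rceil$. Treating even and odd blocks separately, we see that more than $2J$ blocks fail with probability at most $2(2N\varepsilon_k)^J\le2e^{-J}$. During a run of blocks that do not fail, $U$ stays within $b_k/5$ of a single point of $\Lambda_k$. With at most $2J$ failures, its oscillation is thus at most $(2J+1)(2N_k+b_k)\le b/40$. A union bound over $n$ proves the claim.

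Now assume (a)--(c), and fix $n\le2N$. Let $n_1\le n$ be the last time immediately preceded by $\lceil b^2/2\rceil$ consecutive hot times, or $0$ if there is none. Hot heights come in runs of length at least $b^2$, and the walk crosses no such run during $[n_1,n]$. So it crosses at most two distinct boundaries between hot and cold heights. By (a), all crossings of one boundary happen within $N_k+1$ steps. Removing these periods leaves at most three intervals, each entirely hot or entirely cold. By (b) and (c),
\[
d_{k+1}(n)\le d_{k+1}(n_1)+3b/40+CN_k\le d_{k+1}(n_1)+b/10 .
\]
If $n_1>0$, then (b) gives $d_{k+1}(n_1)\le b/40$. If $n\ge N$, then by (a) the walk has climbed more than $2V_{k+1}^2$. It has therefore crossed a $(k+1)$-window, and $n_1>0$. This proves both bounds.
\end{proof}

Let $j\le k$ and $u\in\Lambda_k$. The transition probabilities of $\PP^j$ and $\PP^k$ agree wherever $|U-u|<b_j/2$. Lemma \ref{l:lanes} at level $j$ and the Markov property therefore give, for $M\ge1$,
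\begin{equation}\label{e:stay}
\PP^k_z\bigl(|U_n-u|\ge b_j/2\text{ for some }n\le M\bigr)\le M\varepsilon_j\qquad\text{if }|U(z)-u|\le b_j/4 .
\end{equation}

\begin{lemma}\label{l:speed}
Let $u\in\Lambda_k$, $|U(z)-u|\le b_k/4$ and $M=b_{k+1}$. Then
\[
\PP^k_z\bigl(\chi(u)\,(Z_M-z)\cdot e_1\ge\lambda M/2\bigr)\ge3/4 .
\]
\end{lemma}

\begin{proof}
Fix $n\in[N_k,M]$. Let $D_j$ be the event that $|U_i-u|<b_j/2$ for all $i\in[n-N_j,n]$. By \eqref{e:stay}, $\PP^k_z(D_k^c)\le M\varepsilon_k$.

Let $1\le j\le k$. Except with probability $Ce^{-cN_j}$, the walk crosses a $j$-window during the first half of $[n-N_j,n]$, and so makes $b_j^2-1$ consecutive steps in it. While $|U-u|<b_j/2$, the drift in such a window points towards $u$. We apply Lemma \ref{l:drift}, with a union bound over the starting time. On $D_j$, except with probability $CN_je^{-cb_{j-1}}$, we get $|U_i-u|\le b_{j-1}/4$ at some time $i$ in that first half. Applying \eqref{e:stay} at the first such time yields $\PP^k_z(D_j\setminus D_{j-1})\le CN_j\varepsilon_{j-1}$.

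Summing over $j$ gives $\PP^k_z(u_0(Z_n)\neq u)\le1/100$ for large $b_0$. The proportion of times $n<M$ with $u_0(Z_n)\neq u$ thus has mean at most $1/50$. It is at most $1/5$ with probability at least $9/10$. In that case the accumulated drift along $\chi(u)e_1$ is at least $3\lambda M/5$. The martingale part has variance at most $M$, and Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{Final proof of Theorem \ref{t:vertical}}

By \eqref{e:kappa} and the Borel--Cantelli lemma, almost surely $\kappa\le k$ on $[-2b_{k+1},2b_{k+1}]$ for all large $k$. For each $z$ and all large $k$, the laws $\PP^\omega_z$ and $\PP^k_z$ then agree up to time $b_{k+1}$.

Given $\phi_{k-1}$, the set $\Lambda_k$ contains a point $u$ with $|u|\le b_k/8$ and $\chi(u)=1$ with probability at least $1/10$. Almost surely this happens for infinitely many $k$. By Lemma \ref{l:speed}, for almost every $\omega$ and every $z$,
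\[
\PP^\omega_z\Bigl(\limsup_{n\to\infty}Z_n\cdot e_1/n\ge\lambda/2\Bigr)\ge3/4 .
\]
This event is invariant under time shifts. By the Markov property and L\'evy's zero--one law, it has probability $1$. The same argument with $\chi(u)=-1$ gives the lower limit. \qed

\section{Towards a sharp mixing condition}\label{s:open}

Our two theorems use different environments, and we have not found one that has both mixing properties. The environment of Theorem \ref{t:vertical} is constant along $e_1$. In Theorem \ref{t:main}, the logarithmic factor appears because the loss of slope and the probability of a wrong capture must be summable over the levels. The following case remains open.

\begin{question}
Suppose that, for every $\varepsilon>0$ and all large $r$, a stationary uniformly elliptic environment restricted to a ball of radius $r$ is independent of its restriction to the complement of the concentric ball of radius $(1+\varepsilon)r$. Does a walk with a uniform upward drift satisfy a LLN with a deterministic velocity?
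\end{question}

\section{Applications}\label{s:applications}

In this section we work in the static case. For $\ell\in\RR^d$, let $A_\ell=\{Z_n\cdot\ell\to+\infty\}$. We also regard $e_1$ as a vector of $\RR^{d-1}$.

\subsection{The directional zero--one law}

In \cite{BZZ}, an environment is polynomially mixing of order $\gamma$ if, for each finite set $G$, functions bounded by $1$ of $\omega|_G$ and of $\omega|_{G+z}$ have covariance $O(|z|^{-\gamma})$, uniformly in the functions. With almost linear range, these covariances vanish for large $|z|$. So no rate of decay in that definition, exponential or faster, implies the zero--one law.

\begin{corollary}
For every $d\ge3$ and $\varepsilon>0$, there is a stationary environment with almost linear range, whose transition probabilities are all within $\varepsilon$ of $1/(2d)$, with the following property. For some $c>0$ and almost every $\omega$,
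\[
\PP^\omega_o(Z_n\cdot e_1/n\to c)>0\qquad\text{and}\qquad\PP^\omega_o(Z_n\cdot e_1/n\to-c)>0 .
\]
In particular $0<\PP(A_{e_1})<1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:main}(1) with $p$ close to uniform, $\delta$ small and $\cV=\{\pm ve_1\}$. By ellipticity, whether $\PP^\omega_z(Z_n\cdot e_1/n\to\pm mv)$ is positive does not depend on $z$. This is therefore a translation-invariant property of $\omega$, and it has positive probability. Almost linear range implies ergodicity, so it holds almost surely.
\end{proof}

\subsection{Kalikow's zero--one law}

For uniformly elliptic i.i.d.\ environments, Kalikow \cite{Kalikow} proved the weaker statement $\PP(A_\ell\cup A_{-\ell})\in\{0,1\}$. It fails here too.

\begin{corollary}
For every $d\ge3$, there is a stationary uniformly elliptic environment with almost linear range such that $0<\PP(A_{e_1}\cup A_{-e_1})<1$.
\end{corollary}

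\begin{proof}
Apply Lemmas \ref{l:independence} and \ref{l:directions} to $\cV=\{ve_1/2,\,ve_1,\,-ve_1\}$, where $\Pi$ fixes the first vector and exchanges the other two. The event $\mathcal E_O$ implies $A_{e_1}$ for the first cycle, and it excludes $A_{e_1}\cup A_{-e_1}$ for the second.
\end{proof}

\end{document}
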